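\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Aq}{A_{\mathfrak q}(\lambda)}
\newcommand{\hf}{\tfrac12}

\title[The unitary dual of $U(p,q)$]{Compact Schur--Weyl duality and the unitary dual of $U(p,q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

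\begin{abstract}
We classify the irreducible unitary representations of $U(p,q)$ for all $p$ and $q$. An irreducible module with real infinitesimal character splits into components indexed by $t\in[0,\frac12]$. It is unitary exactly when the two extreme components come from weakly fair $\Aq$ modules, the others are generating functions of domino tilings, and an adjacency rule and a parity rule hold. The extreme components are treated with the functors $\Hom_K(\mu,X\otimes V^{\otimes k})$ to graded Hecke algebras of type $B$. The others are treated with the cluster structure on the Grothendieck ring of the groups $GL_r(\C)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G=U(p,q)$, $n=p+q$, $K=U(p)\times U(q)$ and $V=\C^n$. The unitary duals of the general linear groups and of the complex classical groups were found by Vogan \cite{V86} and Barbasch \cite{B}. The unitary dual of $G$ is known when $\min(p,q)\le2$, see \cite{KS,WZ}. For arbitrary $p$ and $q$ it is known in special ranges, such as regular integral infinitesimal character \cite{SR}. The algorithm of \cite{ALTV} and the criterion of \cite{DV} apply to any single representation, but they do not give a list. In this paper we determine the unitary dual of $G$ for all $p$ and $q$.

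We start from the functors
$$F_{\mu,k}(X)=\Hom_K(\mu,X\otimes V^{\otimes k})$$
of Ciubotaru and Trapa \cite{CT}. For orthogonal and symplectic groups, Calvert \cite{C} made an algebra containing the hyperoctahedral group act on $F_{\mu,k}(X)$ for every Harish-Chandra module $X$, and used the preservation of unitarity as a test. For $G$ the algebra is a graded Hecke algebra of type $B$ \cite{EFM}. We let $\mu$ and $k$ grow, so that no module is lost, and use the test to import results from $p$-adic groups.

By \cite[Theorem 16.10]{Kn} and \cite{V86} it is enough to treat an irreducible $X$ with real infinitesimal character. Sort the coordinates of this character by their distance $t\in[0,\frac12]$ from $\frac{n-1}2+\Z$. The Langlands parameter of $X$ splits accordingly. We obtain a module $X_0$ of a smaller unitary group, modules $X_t$ of complex general linear groups for $0<t<\frac12$, and, from $t=\frac12$, a module $X^\sharp$ of an auxiliary unitary group. Each component has a set $S_t$ of vertices in the square grid $\Z\times\Z_{\ge1}$, whose vertices are coloured good and bad like a chessboard (Definitions \ref{vertex} and \ref{domino}). The integers $\partial_t(v)$ count certain entries of the Langlands parameter (Definition \ref{defect}).

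\begin{theorem}\label{main}
An irreducible Harish-Chandra module $X$ of $U(p,q)$ with real infinitesimal character is unitary if and only if the following conditions hold.
\begin{enumerate}
\item[(i)] $X_0$ and $X^\sharp$ are weakly fair $\Aq$ modules.
\item[(ii)] $X_t$ is a domino representation for $0<t<\frac12$.
\item[(iii)] For $0\le t<t'\le\frac12$, no good vertex of $S_t$ is adjacent to a vertex of $S_{t'}$.
\item[(iv)] $\partial_t(v)$ is even for $0\le t\le\frac12$ and $v\in S_t$.
\end{enumerate}
\end{theorem}

The case $X=X_0$ is the good parity form of a conjecture of Vogan \cite{T}, checked for $U(p,2)$ in \cite{WZ}. It is one step of the proof, and we deduce it from the $p$-adic theorem of Atobe and M\'inguez \cite{AM2}. Through that theorem our result depends on Arthur's classification \cite{Ar} for split odd orthogonal groups.

To test $X$ in general, we induce it together with so many Stein complementary series that all constituents have a simple form, and we compare the signs of the induced Hermitian form on these constituents. Unitary induction is used as a test in \cite{AM2}, and the device of clearing Laurent denominators is taken from \cite{HL,KK}. The link between such Laurent expansions and tilings is due to Speyer \cite{Sp}; see also \cite{MMSV}. Translation functors are compared with Jacquet functors in \cite{CW,DHXZ}, and \cite{DHXZ} matches the Arthur packets of $G$ with $p$-adic ones.

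In Section \ref{prelim} we define the components of $X$. Section \ref{laurent} introduces domino representations and characterises them by their poles. In Section \ref{functors} we set up the functors $F_{\mu,k}$. We apply them to the component $t=0$ in Section \ref{arthur}, and to the principal series needed for $t=\frac12$ in Section \ref{principal}. Section \ref{forms} computes signs of Hermitian forms, and Section \ref{dual} proves Theorem \ref{main}.

\section{Preliminaries}\label{prelim}

All modules of real groups have finite length and real infinitesimal character. We use one symbol for a module and its class in the Grothendieck group. Normalised parabolic induction is written $\times$ for general linear groups and $\rtimes$ for unitary groups. Put $\Lambda=\frac{n-1}2+\Z$ and $\xi=\mathrm{diag}(1_p,-1_q)\in K$.

\begin{definition}
Let $a,b\in\mathbb R$ with $a+b\in\Z$. The \emph{arc} $x_{a,b}$ is the character $z\mapsto z^a\bar z^{-b}$ of $\C^\times$. Its \emph{class} is the common distance of $a$ and $b$ from $\Lambda$. The \emph{norm} of a product of arcs is $\sum(a-b)^2$. If a polynomial in arcs has a unique term of largest norm, we denote that term by $\lead$. We extend $\lead$ multiplicatively to quotients.
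\end{definition}

A limit of discrete series $\delta$ is given by a sequence $\gamma_1\ge\gamma_2\ge\cdots$ in $\Lambda$ with signs $\eta_i$, such that $\eta_i\ne\eta_{i+1}$ when $\gamma_i=\gamma_{i+1}$. For $a\in\Lambda$, the module $x_{a,a}\rtimes\delta$ is the sum of the limits obtained by inserting $(a,+)$ and $(a,-)$. There is one summand if $a$ is among the $\gamma_i$, and there are two otherwise.

A \emph{parameter} $\phi$ consists of $\delta$ and a multiset of arcs, taken up to $x_{a,b}\sim x_{b,a}$, none of the form $x_{a,a}$ with $a\in\Lambda$. Inducing gives a standard module $I(\phi)$. Its Langlands quotients $L(\phi)$ exhaust the irreducible modules, and the other constituents of $I(\phi)$ have smaller norm.

A lowest $K$-type of $L(\phi)$ is found as follows \cite[Chapter 6]{V81}. For each arc insert into $\delta$ two consecutive entries $\frac{a+b}2$ with opposite signs. Keep the signs alternating, starting with $+$ when there is a choice. The highest weight has coordinates
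\begin{equation}\label{lkt}
\gamma_i-\hf\textstyle\sum_j\eta_i\eta_j\sgn(j-i),
\end{equation}
where the terms with $\gamma_i=\gamma_j\notin\Lambda$ are omitted. The coordinates with $\eta_i=-$ belong to $U(q)$.

Let $A=\Z[x_{a,b}:a,b\in\Lambda]$. It is a Grothendieck ring of modules of the groups $GL_r(\C)$, so it has a basis of irreducible elements. Put $\tau(s)=\tau\otimes(\det\overline{\det})^s$, so that $x_{a,b}(s)=x_{a+s,b-s}$. Let $B$ be the polynomial ring on the arcs of class $\frac12$, with $x_{a,b}=x_{b,a}$. The map $\tau\mapsto\tau(\frac12)$ sends $A$ onto $B$.

Let $\phi_t$ be the part of $\phi$ of class $t$, where $\phi_0$ includes $\delta$. Let $Q(\phi,\psi)$ be the polynomial recording the multiplicities of $L(\psi)$ in the Jantzen layers of $I(\phi)$. It is given by a Kazhdan--Lusztig--Vogan polynomial of the dual symmetric pair \cite{ABV}, \cite[\S18]{ALTV}. This pair is a product over the classes. Its factors are $(GL_r,O_r)$ for $t=0$, $(GL_r\times GL_r,GL_r)$ for $0<t<\frac12$, and $(GL_{2r},Sp_{2r})$ for $t=\frac12$. Hence $Q(\phi,\psi)=\prod_tQ(\phi_t,\psi_t)$, and differences of lengths are additive over the classes. In particular $B$ also has a basis of irreducible elements, and the irreducible modules are exactly the products
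\begin{equation}\label{factor}
X=L(\phi)=\Big(\prod_{0<t<1/2}X_t(t)\Big)X_{1/2}\rtimes X_0 .
\end{equation}
Here $X_0=L(\phi_0)$, and $X_t\in A$, $X_{1/2}\in B$ are the irreducible elements whose leading terms give $\phi_t$.

\begin{definition}
Let $1_N$ be the trivial module of the compact group $U(N)$. For a multiset of arcs $\mathfrak a$ with endpoints in $(-\frac N2,\frac N2)$, let $L_N(\mathfrak a)$ be the Langlands constituent of $\mathfrak a\rtimes1_N$. Put $X^\sharp=L_N(\phi_{1/2})$, with $N$ large and $N\not\equiv n \bmod 2$.
\end{definition}

Theorems \ref{good} and \ref{shift} will show that condition (i) does not depend on $N$.

\begin{definition}\label{vertex}
A \emph{vertex} is a pair $v=(m,l)\in\Z\times\Z_{\ge1}$. We identify it with the segment of $l$ numbers, in steps of $1$, with midpoint $\frac m2$. It is \emph{good} if this segment lies in $\Lambda$, and \emph{bad} otherwise. Its neighbours are $(m\pm1,l)$ and $(m,l\pm1)$. Let $u_v$ be the character $(\det/|\det|)^m$ of $GL_l(\C)$. Let $S_0$ (resp.\ $S_{1/2}$) be the set of good (resp.\ bad) $v$ for which $u_v\rtimes X$ is reducible.
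\end{definition}

A weakly fair $\Aq$ is given by a list of good segments with weakly decreasing midpoints, each with a signature $(p_i,q_i)$. It is unitary, and it is irreducible or zero \cite{V84,T}.

\begin{remark}\label{explicit}
Under condition (i) the sets $S_0$ and $S_{1/2}$ are explicit. By \eqref{factor} and Theorem \ref{shift} we may replace $X$ by $X_0$ or $X^\sharp$ in their definition. The module $u_v\rtimes\Aq$ is the sum of the $l+1$ modules obtained by inserting the segment $v$ twice, with signatures $(j,l-j)$ and $(l-j,j)$ \cite{Ma}. The tableau rule of \cite{T} says which of these are nonzero.
\end{remark}

\begin{definition}\label{defect}
For $v=(m,l)$ let $n_v(\phi_t)$ be the number of arcs of $\phi_t$ with $a+b=m$ and $\big||a-b|-l\big|<1$. Put
$$\partial_t(v)=\sum_{t'>t}n_v(\phi_{t'})\quad(v\text{ good}),\qquad
\partial_t(v)=\kappa_v+\sum_{t'<t}n_v(\phi_{t'})\quad(v\text{ bad}).$$
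If $l$ is even, $\kappa_v=1+\#\{i:\gamma_i=\frac m2\}$. If $l$ is odd and $(\gamma_i,\gamma_{i+1})=(\frac{m+1}2,\frac{m-1}2)$ for some $i$, then $\kappa_v=0$ when $\eta_i=\eta_{i+1}$ and $\kappa_v=1$ otherwise. The remaining bad vertices are \emph{exceptional}, and for them $\kappa_v$ is arbitrary.
\end{definition}

The arbitrary values do not affect Theorem \ref{main}. An exceptional $v$ has a neighbour $w=(2a,l)$ with $a$ not among the $\gamma_i$. Since $\lead u_w$ contains $x_{a,a}$, the module $u_w\rtimes X$ has two constituents of largest norm. So $w\in S_0$, and (iii) keeps $v$ out of every $S_t$.

Every irreducible module of $G$ with real infinitesimal character is Hermitian \cite{ALTV}. We use three more standard facts \cite{Kn,V86}.
\begin{enumerate}
\item[(U1)] If $\sigma$ and $X$ are Hermitian and $\sigma\rtimes X$ is irreducible, then it is unitary if and only if $\sigma$ and $X$ are.
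\item[(U2)] Unitarity is constant along a path of irreducible induced modules.
\item[(U3)] The module $u_v(s)\times u_v(-s)$ is unitary for $|s|<\frac12$. It is Hermitian and not unitary for $\frac12<|s|<1$.
\end{enumerate}
The Hermitian dual of $u_v(s)$ is $u_v(s)^h=u_v(-s)$. The modules $u_v(\pm s)\rtimes X$ have the same constituents.

\section{Laurent expansions and domino representations}\label{laurent}

In this section we expand the irreducible elements of $A$ and $B$ in terms of characters, and we find the elements of $A$ with only simple poles.

Weyl's character formula gives $u_v=\pm\det(x_{a,b})_{a,b\in v}$, and $\lead u_v$ is the product of the entries with $a+b=m$. Define elements of $A$ by
$$y_v=u_v,\quad y_v'=u_v(-1)\quad(v\text{ good}),\qquad y_v=u_v(-\hf),\quad y_v'=u_v(\hf)\quad(v\text{ bad}).$$
Add to the grid a row of points $(m,0)$ with $y_{(m,0)}=1$. Orient the vertical edges from good to bad and the horizontal edges from bad to good. Every unit square is then an oriented cycle. Dodgson's identity reads
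$$y_vy_v'=\prod_{w\to v}y_w+\prod_{v\to w}y_w .$$
Put $\hat y_v=\prod_{w\to v}y_w\big/\prod_{v\to w}y_w$.

The functor of \cite{CW} identifies the irreducible elements of $A$ with simple modules of Hecke algebras of type $A$, hence with the dual canonical basis of the coordinate ring of matrices. The solid minors $y_v$ inside a square block form a cluster of that ring \cite{FZ,OPS}, and the $y_v'$ are its mutations. So the following results of \cite{KKKO,KK} apply.
\begin{enumerate}
\item[(C1)] Monomials in the $y_w$ are irreducible, and remain so if one variable $y_v$ is replaced by $y_v'$. Any element of $A$, multiplied by a suitable monomial in the $y_w$ with $w\neq v$, is a combination of monomials of these two kinds.
\item[(C2)] An irreducible $\tau$ has the form $y^g\sum_{0\le e\le f}a_e\hat y^e$ with $a_e\ge0$ and $a_0=a_f=1$. It is determined by its top term $y^g$, and also by its bottom term $y^g\hat y^f$.
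\item[(C3)] For large $J$, the part of $y_v^J\tau$ with $e_v=0$ is irreducible, and so is the part with $e_v=f_v$.
\end{enumerate}
The two parts in (C3) are the head and the socle of $y_v^J\times\tau$. Indeed every constituent commutes with $y_v$, so it has constant $e_v$, and this constant gives its grading shift. Only the head and socle have extreme shifts \cite[\S4]{KKKO}.

Let $w=(m,l)$ and $0<|s|<\frac12$. Then $\lead u_w(s)$ has exactly one arc with $|a-b|\in(i,i+1)$ for each $0\le i<l$. Hence
\begin{equation}\label{count}
n_v(\lead y_w(t))\text{ is odd if and only if }v=w\qquad(0<t<\hf).
\end{equation}
If $v$ is good, a direct count gives the same statement for $t=\frac12$.

Call a Laurent monomial in the $y_v(\frac12)$ \emph{reduced} if all good vertices have exponent $0$ or $1$.

\begin{lemma}\label{badmon}
Every element of $B$ is a unique combination of reduced Laurent monomials. Those without negative exponents are irreducible.
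\end{lemma}

\begin{proof}
For bad $w$, $y_w(\frac12)=u_w$ is a principal minor of the symmetric matrix $(x_{a,b})$. For good $v$ put $z_v=y_v(\frac12)$. In $B$ it equals $y'_v(\frac12)$, so $z_v^2$ is a sum of two monomials in the $u_w$. If $a>b$, then $x_{a,b}$ is a corner entry of some $z_v$. Its cofactor is a principal minor, and the other entries have smaller norm. So the reduced monomials span, by induction. They are independent because their leading terms are distinct, by \eqref{count} and the multiplicative independence of the $\lead u_w$.

A monomial $u^g$ in the $u_w$ is irreducible, being unitary induction in bad parity \cite{MR}. Let $z$ be a product of distinct $z_v$, and let $\beta$ be a constituent of $zu^g$. Then $z\beta$ is a partial sum of the polynomial $z^2u^g$ in the $u_w$. By uniqueness $\beta=zR$, with $R$ a Laurent polynomial in the $u_w$. The Newton polytope of $z^2R$ lies in that of $z^2u^g$. This forces $R=u^g$.
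\end{proof}

The monomials in the expansion of an irreducible element of $A$ or $B$ are its \emph{states}. By (C1) and Lemma \ref{badmon} their coefficients are positive.

\begin{definition}\label{domino}
Let $S$ be a finite set of vertices. A \emph{square of $S$} is a unit square with all corners in $S$. A vertex of $S$ is on the \emph{boundary} if it lies on fewer than four squares of $S$. A \emph{domino diagram} is a pair $(S,D)$, where $D$ is a set of arrows such that:
\begin{enumerate}
\item each square of $S$ has exactly one side in $D$, and each arrow of $D$ lies on two squares of $S$;
\item the arrows inside $S$ that are not in $D$ contain no oriented cycle;
\item no two arrows of $D$ have the same tail.
\end{enumerate}
Thus $D$ tiles the squares of $S$ by dominoes. Let $D(v,w)$ be $1$ if $v\to w$ lies in $D$ and $0$ otherwise. Let $\Sigma$ be the set of $e:S\to\Z_{\ge0}$ with $e\le1$ on the boundary and
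$$e_v-e_w+D(v,w)\in\{0,1\}\quad\text{for every arrow $v\to w$ inside $S$}.$$
A \emph{domino representation} is a Laurent polynomial $Z=y^g\sum_{e\in\Sigma}\hat y^e$, where
$$g_v=-1+\#\{w\in S:w\to v\}-\#\{\text{arrows of $D$ at $v$}\}\qquad(v\in S).$$
The $g_v$ with $v\notin S$ are any integers, almost all zero, such that no negative power of these $y_v$ occurs. When $X_t=Z$ we put $S_t=S$.
\end{definition}

For example, $S=\emptyset$ gives the monomials, and $S=\{v\}$ gives $y_v'$ times a monomial in the other variables. We write $y^g\hat y^e=y^{g(e)}$, and $\mathbf1_U$ for the indicator function of $U$.

\begin{lemma}\label{flips}
The set $\Sigma$ is finite, contains $0$ and $\mathbf1_S$, and is closed under $\max$ and $\min$. Moreover:
\begin{enumerate}
\item[(a)] For $e\in\Sigma$ and $v\in S$ we have $g(e)_v\ge-1$. If equality holds, exactly one of $e\pm\mathbf1_v$ is in $\Sigma$. Otherwise neither is.
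\item[(b)] If $e\le f$ are distinct elements of $\Sigma$, then $e+\mathbf1_v\in\Sigma$ for some $v$ with $e_v<f_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first sentence is clear. For an arrow $v\to w$ meeting $S$, put $o(v,w)=e_v-e_w+D(v,w)$. Here we read $e=1$ at a tail outside $S$ and $e=0$ at a head outside $S$. Then $o\in\{0,1\}$, and $1-g(e)_v$ is the sum of $o$ over the four arrows at $v$.

(a) Any arrows $w\to v\to w'$ lie on a unit square. If it is a square of $S$, the sum of $o$ around it is $1$. If not, $o(w,v)+o(v,w')=e_w-e_{w'}\le1$. So $o$ is never $1$ on both an incoming and an outgoing arrow. Thus $g(e)_v\ge-1$, with equality when $o=1$ on both incoming arrows or on both outgoing arrows. These two conditions are necessary for $e+\mathbf1_v\in\Sigma$ and $e-\mathbf1_v\in\Sigma$ respectively.

They are also sufficient. In the first case, if $v$ is on the boundary, take $w\to v$ on a unit square that is not a square of $S$. Then $e_v=e_w-1=0$. In the second case $e_v>0$, since otherwise both outgoing arrows would lie in $D$.

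(b) Say that $w$ blocks $v$ if $w\to v$ has $o=0$ or $v\to w$ has $o=1$. If $f-e$ is maximal at $v$ and $w$ blocks $v$, then $w\in S$ and $f-e$ is maximal at $w$. Suppose that all such $v$ are blocked. We get a cycle with $o=0$ on its forward arrows and $o=1$ on its backward arrows. The signed sums of $o$ and of $D$ along a cycle agree, so $D=o$ on this cycle. Replace each backward arrow by the other three sides of a square of $S$. The result contradicts (2). So some such $v$ is not blocked, and (a) applies.
\end{proof}

\begin{lemma}\label{domirr}
A domino representation is an irreducible element of $A$.
\end{lemma}

\begin{proof}
Let $\Sigma'\ne\emptyset$ be the subset of $\Sigma$ obtained by fixing $e$ on some $U\subset S$. Let $M$ be a monomial in the $y_v$, $v\in U$, divisible by all of them. We show by induction on $|\Sigma'|$ that $Z=M\sum_{e\in\Sigma'}y^{g(e)}$ is irreducible. By Lemma \ref{flips}(a) the terms containing $y_v^{-1}$ pair off into multiples of $y_v'$. The $y_v$ are distinct primes of $A$, so $Z\in A$. If $|\Sigma'|=1$, use (C1).

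Otherwise take a rightmost vertex $v$ at which $e_v$ is not constant on $\Sigma'$. Then $e_v$ takes exactly two values, and $Z=Z^-+Z^+$ accordingly. By induction $y_v^JZ^\pm$ are irreducible.

Write $Z=\sum b_i\tau_i$ with distinct irreducible $\tau_i$ and $b_i\ne0$. By (C2), a maximal top term or a minimal bottom term among the $\tau_i$ cannot cancel. So all states of all $\tau_i$ lie between the top and bottom terms of $Z$, and $\tau_i=\tau_i^-+\tau_i^+$ as well. By (C2) and (C3), the nonzero $y_v^J\tau_i^-$ are distinct irreducible elements, and likewise for $+$. So exactly one $\tau_i^-$ and exactly one $\tau_i^+$ is nonzero. Hence $Z$ is irreducible unless $Z^-\in A$.

By Lemma \ref{flips}(b), $Z^-$ has a term containing $y_v^{-1}$. As $e_v$ is constant on $Z^-$, the sum of these terms is not a multiple of $1+\hat y_v$. So $Z^-\notin A$ by (C1).
\end{proof}

\begin{theorem}\label{simple}
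An irreducible $\tau\in A$ is a domino representation if and only if all exponents in all its states are at least $-1$.
\end{theorem}

\begin{proof}
One direction is Lemma \ref{flips}(a). For the other, write $\tau$ as in (C2), let $S$ be the support of $f$, and induct on $|S|$. The case $S=\emptyset$ is clear.

For $v\in S$ let $\tau^v$ be the part of $\tau$ with $e_v=0$. By (C3) and induction, $y_v^J\tau^v$ is a domino representation, with data $S',D',\Sigma'$. Choose $v$ with $|S'|$ maximal, and let $f'=\max\Sigma'$. Some $e\in\Sigma'$ has $g(e)_v=-1$. Otherwise $\tau^v$ would be irreducible by Lemma \ref{domirr}, with the same top term as $\tau$. For any such $e$, (C1) shows that $e+\mathbf1_v$ gives a state of $\tau$. Adding $\mathbf1_v$ lowers $g(e)_w$ when $v\to w$. Let $O=\{w\in S':v\to w\}$. By the hypothesis and Lemma \ref{flips}(a),
\begin{equation}\label{star}
e\in\Sigma',\quad g(e)_v=-1,\quad w\in O\quad\Longrightarrow\quad e+\mathbf1_w\notin\Sigma'.
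\end{equation}

Take $e\in\Sigma'$ maximal with $g(e)_v=-1$. If $e+\mathbf1_w\in\Sigma'$, this step raises the exponent at $v$. Then $w\in O$, against \eqref{star}. So $e=f'$, and $f'+\mathbf1_v$ gives a state of $\tau$. The maximality of $|S'|$ now shows that $S=S'\cup\{v\}$. The neighbours of $v$ in $S'$ are on its boundary, where $f'=1$. Hence, for $e\in\Sigma'$,
\begin{equation}\label{gv}
g(e)_v=-1+\#\{w\in S':w\to v,\ e_w=0\}-\#\{w\in O:e_w=0\}.
\end{equation}

If $O=\emptyset$, no square of $S$ contains $v$, and we put $D=D'$. Suppose $O\neq\emptyset$, and let $e$ be the largest element of $\Sigma'$ vanishing on $O$. By Lemma \ref{flips}(b) and \eqref{star}, $g(e)_v\ge0$. By \eqref{gv}, $O$ has one element $w$, and both vertices $w_1\to v$ lie in $S'$ and have $e_{w_1}=0$. Let $U$ be the set of vertices reached from $w$ by oriented paths in $S'$ avoiding $D'$. Then $\mathbf1_{S'\setminus U}\in\Sigma'$, so $\mathbf1_{S'\setminus U}\le e$ and $w_1\in U$.

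The steps of such a path are alternately horizontal and vertical. Three consecutive steps $s,s',-s$ go around a square whose fourth side is in $D'$. Going around the other half of this domino replaces them by $-s,s',s$. So parallel steps may be permuted. A path from $w$ to $w_1$ contains the step $w_1-v$, which is parallel to its first step. Moving it to the front gives $w+w_1-v\in S'$. Thus the squares of $S$ at $v$ are exactly the two along $v\to w$. Put $D=D'\cup\{v\to w\}$.

In both cases $(S,D)$ is a domino diagram. By \eqref{gv}, $g$ agrees on $S$ with the exponents of Definition \ref{domino}. Let $Z=y^g\sum_{e\in\Sigma}\hat y^e$, and take a large monomial $M$ in variables outside $S$. Then $MZ$ and $M\tau$ are irreducible, by Lemma \ref{domirr} and (C3), and they have the same top term. So $\tau=Z$. By (C1) it has no pole outside $S$.
\end{proof}

\section{Functors from Harish-Chandra modules to $\HH_k(c)$-modules}\label{functors}

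In this section we show that the functors $F_{\mu,k}$ preserve irreducibility and unitarity, and we compute their effect on characters.

\begin{definition}
The algebra $\HH_k(c)$ is generated by $W(B_k)=\langle s_1,\dots,s_{k-1},\theta\rangle$ and commuting elements $\epsilon_1,\dots,\epsilon_k$. The cross relations are
$$s_i\epsilon_i-\epsilon_{i+1}s_i=1,\qquad\theta\epsilon_k+\epsilon_k\theta=2c,$$
and each generator of $W(B_k)$ commutes with the $\epsilon_j$ that it fixes. The star operation is $w^*=w^{-1}$, $\epsilon_i^*=w_0\epsilon_iw_0$. The \emph{words} of a module $M$ are the joint generalised eigenvalues of $(\epsilon_1,\dots,\epsilon_k)$, and $\ch M$ is their formal sum. The $\HH_{k-1}(c)$-module $D_rM$ is the generalised $r$-eigenspace of $\epsilon_1$.
\end{definition}

Let $\mu=\det^{\mu_1}\boxtimes\det^{\mu_2}$, and put
$$h=\hf(\mu_1+\mu_2-1),\qquad c=\hf(p-q-\mu_1+\mu_2).$$
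Number the factors of $X\otimes V^{\otimes k}$ from $0$, and let $\Omega_{ij}=\sum(E_{ab})_i(E_{ba})_j=\Omega_{ij}^{\mathfrak k}+\Omega_{ij}^{\mathfrak p}$. Write $F=\bigoplus_kF_{\mu,k}$. This functor is exact. For irreducible $X$ the centre of $G$ singles out one $k$. Parts (a) and (b) of the next lemma follow \cite{EFM,CT,C}.

\begin{lemma}\label{functor}
\begin{enumerate}
\item[(a)] $\HH_k(c)$ acts on $F_{\mu,k}(X)$, with $s_i$ permuting the factors, $\theta=(\xi)_k$ and $\epsilon_i=h-\frac{n-1}2-\sum_{j<i}\Omega_{ji}$.
\item[(b)] An invariant Hermitian form on $X$ induces one on $F(X)$. If $X$ is unitary, so is $F(X)$.
\item[(c)] If $X$ is irreducible, $F(X)$ is irreducible or zero. If it is nonzero, it determines $X$ among the irreducible modules with the same infinitesimal character.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Only the relation between $\theta$ and $\epsilon_k$ needs checking. The operator $\theta$ commutes with $\Omega^{\mathfrak k}_{jk}$ and anticommutes with $\Omega^{\mathfrak p}_{jk}$. On the $\mu$-isotypic space, $\sum_{j<k}\Omega_{jk}^{\mathfrak k}$ acts on the last factor by $\mu_1-p$ on $\C^p$ and by $\mu_2-q$ on $\C^q$. So it equals $h-\frac{n-1}2-c\theta$, which gives the relation.

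(b) Use the standard inner product on $V$. The operator $\Omega_{0i}^{\mathfrak p}$ is skew-adjoint and anticommutes with $w_0$. The other terms of $\epsilon_i$ are self-adjoint and commute with $w_0$.

(c) These statements hold for the action of $(U(\mathfrak g)\otimes\End V^{\otimes k})^K$, by the theorem of Harish-Chandra in the form of \cite{LM}. Divide $U(\mathfrak g)\otimes\End V^{\otimes k}$ by the left ideal generated by the $Y-\mu(Y)$, with $Y\in\mathfrak k$ acting diagonally. The associated graded space is $S(\mathfrak p)\otimes\End V^{\otimes k}$. By the first fundamental theorem for $GL_p\times GL_q$, its invariants are generated by $W(B_k)$, the $\Omega_{0i}^{\mathfrak p}$ and the traces of even powers on $\mathfrak p$. These traces are symbols of central elements of $U(\mathfrak g)$, and $2\Omega_{0i}^{\mathfrak p}=w_0\epsilon_iw_0-\epsilon_i$. So the action is generated by $\HH_k(c)$ and the centre of $U(\mathfrak g)$.
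\end{proof}

A $K$-type $\tau$ contributes to $F(X)$ exactly when $\mu\otimes\tau^*$ is a polynomial representation.

Let $T_a$ be the summand of $-\otimes V$ that raises a coordinate $a$ of the infinitesimal character to $a+1$. On it $\Omega_{01}$ has eigenvalue $a-\frac{n-1}2$. Hence
\begin{equation}\label{DT}
D_{h-a}\circ F=F\circ T_a .
\end{equation}
The module $(x_{a,b}\rtimes X)\otimes V$ has class $(x_{a+1,b}+x_{a,b+1})\rtimes X+x_{a,b}\rtimes(X\otimes V)$. The multiplicity of $\mu$ in $x_{a,b}\rtimes X$ equals that in $X$ if $a+b=2h+1$, and is zero otherwise. Write $\star$ for the shuffle product and $[r]_i$ for the word $(r,r-1,\dots,r-i+1)$. With \eqref{DT} we obtain
\begin{equation}\label{shuffle}
\ch F(x_{a,b}\rtimes X)=\sum_{i+j=2h+1-a-b}[h-a]_i\star[h-b]_j\star\ch F(X).
\end{equation}

\section{Images of unitary modules}\label{arthur}

In this section we compare $F(X)$ with representations of split $p$-adic odd special orthogonal groups. This determines $X_0$, and it proves Theorem \ref{main} when the other components are monomials.

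Let $c\in\frac12+\Z$ and $d=|c|-\frac12$. Write $R_a$ for the $a$-dimensional irreducible representation of $SL_2(\C)$. Let $\rho_d$ be the unipotent supercuspidal representation with parameter $R_2\oplus R_4\oplus\dots\oplus R_{2d}$. To make the group split we add, if necessary, the twist of $R_2$ by the unramified quadratic character. This summand plays no further role. We need three results.
\begin{enumerate}
\item[(P1)] The irreducible $\HH_k(c)$-modules with real words correspond to the irreducible subquotients of the representations $|\cdot|^{r_1}\times\dots\times|\cdot|^{r_k}\rtimes\rho_d$ with $r_i$ real. Words correspond to exponents of the minimal Jacquet module, and unitary modules to unitary representations \cite{L89,L95,BC}.
\item[(P2)] For $r\ne0$ and $\pi$ irreducible, the last nonzero $D_r^j\pi$ is a multiple of one irreducible representation, which together with $j$ determines $\pi$ \cite[\S3]{AM1}. By induction, irreducible modules without the letter $0$ have linearly independent characters and are determined by their sets of words.
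\item[(P3)] The good parity part of an irreducible unitary representation is of Arthur type. Let $\pi_0$ be of Arthur type and good parity, and let $\tau_1,\dots,\tau_r$ be distinct unitary Speh representations. If $\tau_1|\cdot|^{1/4}\times\dots\times\tau_r|\cdot|^{1/4}\rtimes\pi_0$ is unitary, then every $\tau_i\rtimes\pi_0$ is irreducible \cite{AM2}; see also \cite{HJLLZ}.
\end{enumerate}
Under (P1), the right side of \eqref{shuffle} is the character of $\Delta[h-a,b-h]\rtimes F(X)$, where $\Delta$ is a generalised Steinberg representation.

\begin{theorem}\label{good}
If $X$ is irreducible and unitary, then $X_0$ is a weakly fair $\Aq$.
\end{theorem}

\begin{proof}
Take $\mu_2-\mu_1=p-q+1$, so that $c=p-q+\frac12$. Take $h$ larger than every coordinate of the infinitesimal character by more than $2n$. By \eqref{lkt}, $F$ kills no module satisfying this bound.

\emph{Step 1.} A letter $h-a$ lies in $\frac12+\Z$ exactly when $a\in\Lambda$. Delete all other letters from the words of $F(X)$. By \eqref{factor} and \eqref{shuffle} we get the words of $\pi_0=F(X_0)$. We also get the words of the good parity part $F(X)_{\mathrm{good}}$, because $F(X)$ embeds in some $\tau\rtimes F(X)_{\mathrm{good}}$ where $\tau$ has no exponent in $\frac12+\Z$. By (P2) the two are equal. By Lemma \ref{functor}, (P1) and (P3), $\pi_0$ lies in the Arthur packet of some $\psi=\bigoplus_iR_{a_i}\boxtimes R_{b_i}$. Put $A_i=\frac{a_i+b_i}2-1$ and $B_i=\frac{a_i-b_i}2$. From now on we assume $X=X_0$ and use only this property of $\pi_0$.

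\emph{Step 2.} Let $r_j=h-\lambda_j$, where $(\lambda_j)$ is the infinitesimal character of $X$. By \eqref{DT}, a word of $\pi_0$ is a shuffle of $n$ runs $(r_j,r_j-1,\dots,r_j'+1)$. Here $(h-r'_j)$ is the infinitesimal character of a module containing $\mu$. By the subquotient theorem, the $r_j'$ consist of $\min(p,q)$ pairs with sum $-1$, the numbers $\frac12,\dots,d-\frac12$, and also $-\frac12$ if $p<q$. So $\pi_0$ has the infinitesimal character of $\bigoplus R_{2r_j+1}$. Therefore the multiset $\{r_j\}$ is the union of the segments $[|B_i|,A_i]$.

Suppose that some $B_i<0$, so that $b_i>4n$. The Aubert dual $\hat\pi_0$ lies in the packet with $a_i$ and $b_i$ exchanged, see \cite{At}. By the closure ordering theorem \cite{HLLZ}, its $L$-parameter contains a twist of some $R_b$ with $b\ge b_i$. By the Langlands classification and \cite{MT}, $\hat\pi_0$ embeds in some $\Delta_1\times\dots\times\Delta_r\rtimes\rho_d$ with one segment of length at least $\frac b2-d>n$. So one of its words has a decreasing subword longer than $n$. But its words are the negatives of those of $\pi_0$, so they are shuffles of $n$ increasing runs. This contradiction shows that all $B_i>0$.

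\emph{Step 3.} Suppose that the $r_j$ are distinct. Consider the representations supported on some $\rho_d$ that lie in packets as in Step 2 with these $r_j$. Each is given by a partition of $\{r_j\}$ into segments and, for a segment of length $b$, one of $b+1$ pairs $(l,\eta)$ \cite{At}. Its Langlands data do not change when a segment with $l=0$ is cut into points. So their number is at most the number of partitions, counted with weight $2$ for a point and $b-1$ for a segment of length $b\ge2$.

This is the number of distinct good range modules $\Aq$ with infinitesimal character $(\lambda_j)$, over all $U(p',q')$ with $p'+q'=n$ \cite{VZ}. Keeping $h$ fixed, Steps 1 and 2 show that $F$ maps these modules into the first set. The map is injective by Lemma \ref{functor}(c), since $d$ and $n$ determine $p'-q'$. So it is bijective.

\emph{Step 4.} In general, order the segments $[B_i,A_i]$ by increasing midpoint, and move them up until they are far apart in this order. M\oe glin's construction \cite{At} obtains $\pi_0$ from a member $\pi'$ of the new packet. It moves the segments back in turn, lowest first, and one step down for $[B,A]$ is $D_A\circ\dots\circ D_B$. By Step 3, $\pi'=F(X')$ for a good range module $X'$ attached to the segments $h-[B,A]$. By \eqref{DT}, each step corresponds to $T_b\circ\dots\circ T_a$, where $[b,a]=h-[B,A]$.

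Let $\Theta$ be the coherent family through $X'$. It satisfies $T_a\Theta(\lambda)=\sum_{\lambda_j=a}\Theta(\lambda+\mathbf1_j)$, and it vanishes when two coordinates in one block agree. So in a surviving term of $T_b\cdots T_a\Theta(\lambda)$, the block in which $b$ is raised has top at most $a$, and all its entries above $b$ are raised. Its midpoint is then at most $\frac{a+b}2$. The blocks already moved have larger midpoints, and the blocks not yet moved lie below $b$. So the only surviving term raises the block $[b,a]$ itself. At the end we reach a weakly fair $\Aq$ whose image is $\pi_0$. By Lemma \ref{functor}(c) it is $X$.
\end{proof}

Steps 3 and 4 are a variant of the comparison in \cite{DHXZ} that does not require the Langlands parameter of $F(X)$.

\begin{theorem}\label{monomial}
Let $Y$ be irreducible, and suppose that every $Y_t$ with $t>0$ is a monomial. Then $Y$ is unitary if and only if $Y_0$ is a weakly fair $\Aq$ and $\partial_0(v)$ is even for all $v\in S_0$.
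\end{theorem}

\begin{proof}
By Theorem \ref{good} we may assume the condition on $Y_0$. By \eqref{count}, $\partial_0(v)$ has the parity of the total exponent of $y_v$. By \eqref{factor}, (C1) and (U2) we may move every factor $y_v(t)$ to $t=\frac14$. By (U1) and (U3) we may then cancel equal factors in pairs. A bad factor can be moved to $t=\frac12$, where it is unitary, and removed. We are left with $Y=\prod_{v\in W}u_v(\frac14)\rtimes Y_0$ for a set $W$ of good vertices.

If $W\cap S_0=\emptyset$, each factor in turn can be moved to $t=0$ and removed, so $Y$ is unitary. Conversely let $Y$ be unitary, and choose $F$ as above. By \eqref{shuffle}, (P2) and the determinantal formula of \cite{Ta}, $F$ turns $u_v(s)\rtimes-$ into $\tau_v|\cdot|^{-s}\rtimes-$ in the Grothendieck group, for $s=0,\frac14$. Here the $\tau_v$ are distinct unitary Speh representations. By (P3), $F(u_v\rtimes Y_0)$ is irreducible for $v\in W$. As $F$ kills no constituent, $v\notin S_0$.
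\end{proof}

\section{Principal series induced from the trivial module of $U(N)$}\label{principal}

Replacing $N$ by $N+1$ exchanges the classes $t$ and $\frac12-t$ in $L_N(\mathfrak a)$. In this section we show that it does not affect unitarity.

\begin{theorem}\label{shift}
Let $\mathfrak a$ be a multiset of $r$ arcs with endpoints in $(-\frac N2,\frac N2)$. Assume that the endpoints do not meet both $\Z$ and $\frac12+\Z$. The constituents of $\mathfrak a\rtimes1_N$ have the form $L_N(\mathfrak b)$. Their multiplicities, and the unitarity of $L_N(\mathfrak a)$, do not change when $N$ is replaced by $N+1$.
\end{theorem}

\begin{proof}
In this range the principal series $x_{a,b}\rtimes1_N$ of $U(N+1,1)$ is irreducible. So only the $GL_2(\C)$ factors of the long intertwining operator have kernels. These kernels have the form $\mathfrak b\rtimes1_N$, with the same endpoints and smaller norm. Induction proves the first claim, without the assumption on $\Z$ and $\frac12+\Z$.

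Next we follow \cite{BM}. Deform all $a-b$ to $0$. By Vogan's signature theorem \cite{V84} and the first claim, the negative part of the form on $X=L_N(\mathfrak a)$ is an integral combination of $K$-characters of modules $\mathfrak b\rtimes1_N$. Such a character depends only on the multiset of sums $a+b$. Its $U(N+r)$-invariants are induced from the corresponding character of the torus of $U(r)$, and these are linearly independent. So $X$ is unitary if its form is definite on the $U(N+r)$-invariants.

Take $\mu_1=0$ and $\mu_2$ large, with parity chosen so that no letter $h-a$ is an integer. By \eqref{lkt} the lowest $K$-type of $L_N(\mathfrak b)$ is trivial on $U(N+r)$, so $F(L_N(\mathfrak b))\ne0$. By the last paragraph, $X$ is unitary if and only if $F(X)$ is unitary for all such $\mu_2$. Here $c=\frac12(N+\mu_2)$, and all letters are nonzero and smaller than $c$ in absolute value.

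On an $\HH_k(c)$-module with such letters, and for $c'\ge c$, put
$$\theta'=\frac{c'}{\epsilon_k}+\frac{\epsilon_k-c'}{\epsilon_k-c}\Big(\theta-\frac c{\epsilon_k}\Big).$$
After localisation, $(\epsilon_k\theta-c)/(\epsilon_k-c)$, with the denominator on the left, is the reflection in $\C(\epsilon_1,\dots,\epsilon_k)\rtimes W(B_k)$ \cite[\S5]{L89}. So replacing $\theta$ by $\theta'$ gives an $\HH_k(c')$-module. This operation is invertible and preserves characters.

It also preserves unitarity. Let $(\,,)$ be an invariant form and $\Gamma=\prod_i(\epsilon_i-c)/(\epsilon_i-c')$. The operators $s_i,\epsilon_i,\theta$ are self-adjoint for $(w_0\,\cdot,\cdot)$. Hence $s_i,\epsilon_i,\theta'$ are self-adjoint for $(w_0\Gamma\,\cdot,\cdot)$, and $(w_0\Gamma w_0'\,\cdot,\cdot)$ is invariant for $\HH_k(c')$. It is nondegenerate and continuous in $c'$, so its signature is constant.

Take $c'=c+\frac12$. By \eqref{shuffle}, $F(\mathfrak a\rtimes1_N)$ and $F(\mathfrak a\rtimes1_{N+1})$ have the same character. One of $c,c'$ lies in $\frac12+\Z$, so their constituents correspond by (P2). By Lemma \ref{functor}(c) and induction on the norm, $F(L_N(\mathfrak a))$ corresponds to $F(L_{N+1}(\mathfrak a))$. Both remaining claims follow.
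\end{proof}

\begin{corollary}\label{background}
Let $N\equiv n \bmod 2$ be large. Then $u_v(s)\rtimes1_N$ is irreducible for $|s|<1$. If $M$ is a monomial in the $y_w$ with $w\ne v$, then $(y_v'M)(t)\rtimes1_N$ is unitary for $0<t<\frac12$.
\end{corollary}

\begin{proof}
For $2s\notin\Z$ irreducibility follows from \eqref{factor}. For $2s\in\Z$ it holds for one parity of $N$ by Lemma \ref{badmon}, hence for both. By (U2), $y_v'(t)\rtimes1_N$ is unitary. Add the factors of $M$ one at a time, by inducing with $u_w$ and deforming it to $y_w(t)$. The module stays irreducible by \eqref{factor} and (C1).
\end{proof}

\section{Hermitian forms}\label{forms}

In this section we show that the components of $X$ interact only through the signs $(-1)^{\partial_t(v)}$.

An irreducible $Y$ has a $c$-invariant form that is positive on its lowest $K$-types \cite{ALTV}. Twisting it by $\xi$ gives an invariant Hermitian form, with Witt class $[Y]$. Let $\varepsilon(Y)$ be the eigenvalue of $\xi$ on the $K$-type \eqref{lkt}. A module $M$ with a nondegenerate invariant form has a Witt class $\sum b_Y[Y]$. We call $\varepsilon(Y)b_Y$ the \emph{signed multiplicity} of $Y$. It has the parity of the multiplicity, and no larger absolute value. The form on $M$ is definite if and only if all constituents are unitary and the signed multiplicities equal the multiplicities up to a common sign.

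Fix an infinitesimal character $\lambda$. For each irreducible $Y$ at $\lambda$, choose a self-adjoint element $f_Y$ of the Hecke algebra of $(\mathfrak g,K)$ that projects $Y$ onto one $K$-type and kills the other irreducible modules at $\lambda$. On a module $M$ with infinitesimal character near $\lambda$, the eigenvalues of $f_Y$ are near $0$ or $1$. Take the signature of $M$ on the generalised eigenspaces near $1$, and divide by the same number for $Y$. This defines the coefficient of $[Y]$ in a \emph{specialisation} $\spe[M]$. The map $\spe$ is additive, is the identity at $\lambda$, and is constant in continuous nondegenerate families. In a degenerating analytic family it is given by the Jantzen layers \cite[\S3]{V84}.

Let $\phi^r$ be obtained from $\phi$ by multiplying every $a-b$ by $r$. For $r\ne1$ near $1$, $I(\phi^r)$ is irreducible. By \cite[Theorem 20.6]{ALTV}, the $c$-invariant form on the copies of $L(\psi)$ in the $j$-th Jantzen layer of $I(\phi)$ has sign
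$$(-1)^{(\ell(\phi)-\ell(\psi)-j)/2+(\ell_o(\phi)-\ell_o(\psi))/2}.$$
Here $\ell$ is the integral length. The orientation number $\ell_o$ counts certain real roots, and the pairs $\{\alpha,-\mathrm{Ad}(\xi)\alpha\}$ of complex nonintegral roots that are both positive on the infinitesimal character. So $\ell_o$ is a sum of terms depending on one class each, plus a term $\omega(\phi)$ from the roots joining different classes. Explicitly, two arcs of different classes contribute
$$[(a-a')(b-b')<0]+[(a-b')(b-a')<0]$$
to $\omega$, where a bracket is $1$ if its condition holds and $0$ otherwise. An arc of positive class and an entry of $\delta$ contribute $[(a-\gamma_i)(b-\gamma_i)<0]$. With $\mathbf i=\sqrt{-1}$ we obtain, as $r\to1^\pm$,
\begin{equation}\label{altv}
\mathbf i^{\omega(\phi)}\spe[L(\phi^r)]=\sum_\psi\prod_tQ^\pm(\phi_t,\psi_t)\;\mathbf i^{\omega(\psi)}\spe[L(\psi)].
\end{equation}
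The matrices $Q^\pm$ are unitriangular for the norm, and depend only on their arguments and on $\Lambda$.

\begin{lemma}\label{local}
Let $\phi'$ be obtained from $\phi$ by moving the arcs of positive class slightly, and let $\phi'_{(t)}$ be the part coming from $\phi_t$. Specialising to the infinitesimal character of $\phi$,
$$\mathbf i^{\omega(\phi)}\spe[L(\phi')]=\sum_{\psi:\ \psi_0=\phi_0}\ \prod_{t>0}C(\phi'_{(t)},\psi_t)\;\mathbf i^{\omega(\psi)}[L(\psi)],$$
where $C$ depends only on its arguments and on $\Lambda$.
\end{lemma}

\begin{proof}
A parameter $\chi$ with infinitesimal character near that of $\phi$ splits into groups $\chi_{(t)}$, according to the classes of the limiting arcs. Let $\bar\omega(\chi)$ be the part of $\omega(\chi)$ coming from different groups. It is unchanged by small moves. Put $\{\chi\}=\mathbf i^{\bar\omega(\chi)}\spe[L(\chi)]$. In these symbols, \eqref{altv} at $\chi$ is a tensor product of unitriangular matrices, one for each group.

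Fix $r>1$ very close to $1$. Let $t>0$, and let $E$ denote the other groups. Assume that $I(E)$ is irreducible. We claim that $\{E,\chi_{(t)}\}$ is a combination of symbols $\{E,\psi_t^r\}$, with $\psi_t$ of class $t$ and with coefficients independent of $E$.

We induct on the norm of the limit $\bar\chi_t$ of $\chi_{(t)}$. In positive classes all reducibility comes from $GL_2(\C)$. So the lower terms in \eqref{altv} have norm smaller by at least $2$, and induction applies to them. Modulo these terms we may rescale $\chi_{(t)}$ slightly and assume that the standard module is irreducible. Join $\chi_{(t)}$ to $\bar\chi_t^{\,r}$ by a generic path. The symbol changes only at reducibility hyperplanes. These say that some $(a-b)\pm(a'-b')$ is a nonzero constant, so rescaling crosses them transversally. By \eqref{altv} each jump consists of lower terms, with coefficients independent of $E$. This proves the claim.

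Now invert \eqref{altv} at $\phi'$ to write $\{\phi'\}$ in terms of symbols $\{\chi^r\}$. Apply the claim for each $t>0$, and then apply \eqref{altv} at the limit. Each step is a tensor product over the groups. In the group $t=0$ the first and last steps are inverse to each other.
\end{proof}

An \emph{elementary square} with centre $(\alpha,\beta)$ is the ratio
$$\frac{x_{\alpha+1/2,\beta-1/2}\;x_{\alpha-1/2,\beta+1/2}}{x_{\alpha+1/2,\beta+1/2}\;x_{\alpha-1/2,\beta-1/2}}.$$
Put $s=t-\frac12$ for good $v$ and $s=t$ for bad $v$. Then $\lead\hat y_v(t)^{\pm1}$ is the product of the elementary squares centred at the $l$ arcs of $\lead u_v(s)$. Increasing $l$ by one adds one square. So the $\lead\hat y_v(t)$ generate all elementary squares of class $t$. They therefore generate all ratios of multisets of class $t$ with the same endpoints.

\begin{lemma}\label{sign}
Fix $t>0$, $\delta$, and the arcs of class other than $t$. Up to a constant, $\varepsilon(L(\phi))\,\mathbf i^{\omega(\phi)}$ is a multiplicative function of $\phi_t$. For suitable $\kappa_v$ at the exceptional vertices, its value on $\lead\hat y_v(t)$ is $(-1)^{\partial_t(v)}$ times a sign depending only on $v$ and $\Lambda$.
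\end{lemma}

\begin{proof}
Let $v=(m,l)$ and $j=\#\{i:\gamma_i=\frac m2\}$. An elementary square changes the sum of $[(a-a')(b-b')<0]$ by $2$ if $|a'-\alpha|$ and $|b'-\beta|$ are both less than $\frac12$, and by $0$ otherwise. So an arc of another class changes $\omega/2$ only if $a'+b'=m$. In that case it contributes
$$[\,|a'-b'-2s|<l\,]+[\,|a'-b'+2s|<l\,].$$
This is odd exactly when $\big||a'-b'|-l\big|<2|s|$. The condition says that the arc is counted by $n_v$ and has class greater than $t$ ($v$ good) or less than $t$ ($v$ bad). The entries of $\delta$ contribute $j$ to $\omega/2$.

By \eqref{lkt}, an arc with midpoint $\gamma$ adds
$$\pi(\gamma)=\gamma+\hf\Big(\sum_{\text{later}}\eta_i-\sum_{\text{earlier}}\eta_i\Big)-\hf\eta$$
to the sum of the $U(q)$-coordinates. The sums run over the entries of $\delta$ after and before the inserted pair. Here $\eta$ is the first sign of the pair if $\gamma\in\Lambda$, and $\eta=0$ otherwise. So $\varepsilon$ is multiplicative, and $\hat y_v$ changes it by $(-1)^{l\Delta}$, where $\Delta=\pi(\frac{m+1}2)-\pi(\frac{m-1}2)$.

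Let $v$ be good. If $l$ is even, then $j=0$. If $l$ is odd, then $\Delta\equiv1+j$. So $j+l\Delta\equiv l$.

Let $v$ be bad. If $l$ is even, then $j+l\Delta\equiv\kappa_v+1$. If $l$ is odd, then $j=0$. For non-exceptional $v$, insert both pairs between $\gamma_i=\frac{m+1}2$ and $\gamma_{i+1}$. This gives $\Delta=1+\frac12(\eta_i+\eta_{i+1})\equiv\kappa_v$. For exceptional $v$, take $\kappa_v=\Delta$.
\end{proof}

Now let $X$ be irreducible. For each positive class $t$ in $X$ choose a monomial $M_t$ such that $M_t^2X_t$ has no negative exponents. For $t=\frac12$ use bad vertices only. By (U3),
$$\sigma=\prod_tM_t(t)\times M_t(t)^h$$
is unitary. The constituents $Y_{\mathbf g}$ of $\sigma\rtimes X$ are indexed by tuples $\mathbf g=(g_t)$ of states. They have components $X_0$ and $M_t^2g_t$, and multiplicities $\prod_t\mult(g_t)$, where $\mult$ is the coefficient of a state.

Let $g^0_t$ be the state with the same leading term as $X_t$. For each state $g$ of $X_t$ fix $e(g)$ with $\lead(g/g_t^0)=\lead\hat y^{e(g)}$, taking $e(g_t^0)=0$. For a set $W$ of vertices put $e_W=\sum_{v\in W}e_v$. Let $W_t(\mathbf g)$ be the set of $v$ for which $\partial_t(v)$, computed for $Y_{\mathbf g}$, is odd. It does not depend on $g_t$, and $W_{1/2}(\mathbf g)$ contains only bad vertices.

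For small $r>0$, replace $M_t(t)$ by $M_t(t-r)$ in $\sigma$. The induced module becomes irreducible, so Lemma \ref{local} computes the Witt class of $\sigma\rtimes X$ up to sign. By Lemma \ref{sign}, the signed multiplicity of $Y_{\mathbf g}$ is
\begin{equation}\label{signed}
\zeta(\mathbf g)\prod_t\mathrm s(g_t).
\end{equation}
Here $\zeta=\pm1$, and replacing $g_t^0$ by $g_t$ multiplies $\zeta$ by $(-1)^{e_W(g_t)}$ with $W=W_t(\mathbf g)$. The numbers $\mathrm s(g)$ depend only on $t$, $X_t$, $M_t$ and $\Lambda$. For the module $L_N(\phi_t)$, with $N\equiv n$ large, $\zeta$ is constant. Hence $|\mathrm s(g)|\le\mult(g)$ and $\mathrm s(g)\equiv\mult(g) \bmod 2$.

\begin{definition}
The component $X_t$ is \emph{$W$-definite} if $(-1)^{e_W(g)}\mathrm s(g)=\pm\mult(g)$ for all its states $g$, with a common sign.
\end{definition}

The module $X$ is unitary exactly when the form on $\sigma\rtimes X$ is definite. So \eqref{signed} gives the following test.

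\begin{corollary}\label{test}
The module $X$ is unitary if and only if, for every $\mathbf g$, the module $Y_{\mathbf g}$ is unitary and each $X_t$ with $t>0$ is $W_t(\mathbf g)$-definite.
\end{corollary}

\section{The unitary dual}\label{dual}

We now decide when a component is $W$-definite, and prove Theorem \ref{main}.

\begin{lemma}\label{necessary}
If $X$ is unitary and $0<t<\frac12$, then $X_t$ is a domino representation.
\end{lemma}

\begin{proof}
Otherwise, by Theorem \ref{simple}, some $y_v$ has exponent at most $-2$ in a state of $X_t$. By (C1) there is a monomial $M$ in the other variables such that $M^2X_t$ has a constituent $(y_v')^jM'$ with $j\ge2$. The corresponding constituent of the unitary module $M(t)\times M(t)^h\rtimes X$ has the form $y_v'(t)\times y_v'(t)^h\rtimes X'$. But $y_v'(t)=u_v(s)$ with $\frac12<|s|<1$. This contradicts (U1) and (U3).
\end{proof}

\begin{lemma}\label{middle}
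A domino representation $X_t$ is $W$-definite if and only if $W\cap S_t=\emptyset$.
\end{lemma}

\begin{proof}
All multiplicities are $1$, so $\mathrm s=\pm1$. By Lemma \ref{flips} the states are connected by steps $g\mapsto g\hat y_v$ with $v\in S_t$, and every $v\in S_t$ occurs. It suffices to show that $\mathrm s$ is unchanged by such a step.

We may take $X=X_t(t)\rtimes1_N$. Write $\sigma=\sigma'\times\sigma''$, where $\sigma'$ collects the factors at $v$. By (C1) the two states make up one constituent $Y'=(y_v'M)(t)\rtimes1_N$ of $\sigma''\rtimes X$. Since $\sigma\rtimes X$ is multiplicity free, their signed multiplicities agree up to a common sign with those in $\sigma'\rtimes Y'$. The form on this module is definite by Corollary \ref{background}.
\end{proof}

\begin{lemma}\label{end}
Let $W$ be a set of bad vertices. Then $X_{1/2}$ is $W$-definite if and only if $X^\sharp$ is a weakly fair $\Aq$ and $W\cap S_{1/2}=\emptyset$.
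\end{lemma}

\begin{proof}
Only finitely many vertices occur in the $e(g)$, so it suffices to treat finite $W$. For large $N$ put
$$X^{(N)}=\prod_{w\in W}u_w(\tfrac14)\rtimes L_N(\phi_{1/2}).$$
Let $N\equiv n$, and apply Corollary \ref{test} to $X^{(N)}$. All $Y_{\mathbf g}$ are unitary, by Theorem \ref{monomial} and Corollary \ref{background}. By \eqref{count}, $W_{1/2}(\mathbf g)$ agrees with $W$ on the vertices that occur. So $X_{1/2}$ is $W$-definite if and only if $X^{(N)}$ is unitary.

By Theorem \ref{shift}, this holds if and only if $X^{(N+1)}$ is unitary. For that module the vertices of $W$ are good, and the component of class $0$ is $X^\sharp$. By Theorem \ref{monomial}, it is unitary if and only if $X^\sharp$ is a weakly fair $\Aq$ and $u_w\rtimes X^\sharp$ is irreducible for all $w\in W$. By Theorem \ref{shift} and \eqref{factor}, the last condition means $w\notin S_{1/2}$.
\end{proof}

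\begin{proof}[Proof of Theorem \ref{main}]
If $X$ is unitary, then (i) and (ii) hold by Theorem \ref{good}, Corollary \ref{test} and Lemmas \ref{necessary} and \ref{end}. So assume (i) and (ii). Apply Theorem \ref{monomial} and Lemmas \ref{middle} and \ref{end} to Corollary \ref{test}. We find that $X$ is unitary if and only if $\partial_t(v)$, computed for $Y_{\mathbf g}$, is even for all $\mathbf g$, all $t\ge0$ and all $v\in S_t$.

For $\mathbf g=(g_t^0)$ this is (iv), since the factors $M_t^2$ do not change parities. It remains to show that these parities are independent of $\mathbf g$ exactly when (iii) holds.

Let $W$ be the set of neighbours of $v$. Let $t'>0$, and assume that $v$ is good if $t'=\frac12$. By \eqref{count}, passing from $g_{t'}^0$ to a state $g$ changes $n_v$ by $e_W(g)$ modulo $2$. The component $X_{t'}$ is $\emptyset$-definite. So $e_W(g)$ is always even if and only if $X_{t'}$ is $W$-definite, that is, if and only if $W\cap S_{t'}=\emptyset$. For good $v\in S_t$ the classes $t'>t$ enter $\partial_t(v)$, and we obtain (iii). For bad $v\in S_t$ the classes $0<t'<t$ enter, and we obtain conditions already contained in (iii).
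\end{proof}

We end with a small example of the parity rule.

\begin{example}
Let $n$ be even, so that $w=(0,1)$ is bad. Let $X_0$ be a weakly fair $\Aq$ such that no neighbour of $w$ lies in $S_0$. Consider
$$X=u_w(\nu_1)\times u_w(\nu_2)\rtimes X_0,\qquad0<\nu_2<\hf<\nu_1<1,\quad\nu_1+\nu_2\ne1 .$$
Its other components are $y_w'$, in class $t=\nu_1-\frac12$, and $y_w$, in class $\frac12-\nu_2$. So $S_t=\{w\}$, and $X$ is unitary if and only if
$$\kappa_w+n_w(\phi_0)+[\nu_1+\nu_2>1]\quad\text{is even}.$$
For $X_0=1_N$ this gives $\nu_1+\nu_2<1$, as in \cite{KS}.

Now let $\delta$ be the discrete series $(\frac12,+),(-\frac12,-)$ of $U(1,1)$, and let $X_0$ be the Langlands constituent of $u_{(0,2)}\rtimes\delta$. By Remark \ref{explicit}, the three neighbours of $w$ are among the segments of $X_0$. Adjacent equal segments of a nonzero $\Aq$ have opposite signatures \cite{T}, so none of the three lies in $S_0$. Here $\kappa_w=1$ and $n_w(\phi_0)=2$. Thus this module of $U(5,5)$ is unitary exactly when $\nu_1+\nu_2>1$.
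\end{example}

\end{document}
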